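\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Vortex dipoles and mixing by ideal fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an unforced ideal fluid on the two-dimensional torus, with smooth vorticity of total mass one, can mix half of the torus to scale $\eps$ in time $O((\log\log 1/\eps)^2)$. The proof rests on a universality theorem: every smooth incompressible flow with zero mean velocity is a limit of smooth Euler flows with bounded total vorticity. The stirring is done by one small vortex dipole, which is steered through its initial condition alone.
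\end{abstract}

\maketitle

\section{Introduction}

\subsection{\it Mixing flows}
Let $\T^2=\R^2/\Z^2$ and $\Omega_L=\{x:0\le x_1<1/2\}$. Following Bressan, we say that $E\subset\T^2$ is {\it mixed at scale $\eps$} if
\[
\tfrac13|B|\le |E\cap B|\le \tfrac23|B|\quad\text{for every disc $B$ of radius $\eps$.}
\]
Suppose that the flow $\Phi_t$ of a smooth divergence free field $v$ carries $\Omega_L$ to such a set at time $T$. Bressan \cite{Br} conjectured that
\begin{equation}\label{bressan}
\int_0^T\|Dv(\cdot,t)\|_{\mathcal Y}\,dt\gtrsim\log(1/\eps)
\end{equation}
with $\mathcal Y=L^1$. Crippa and De Lellis \cite{CDL} proved \eqref{bressan} for $\mathcal Y=L^p$, $p>1$, and for $L\log L$. Had\v zi\'c, Seeger, Smart and Street \cite{HSSS} reached the Hardy space $h^1$. The logarithm is attained by the flows in \cite{YZ}, \cite{ACM}. For $\mathcal Y=L^1$ there is a much weaker lower bound due to Huysmans and Said \cite{HS}, and the conjecture itself was recently disproved by Bou-Rabee and Cooperman \cite{BC}, who mix at cost $O(\log(1/\eps)/\log\log(1/\eps))$.

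\subsection{\it Mixing by an ideal fluid}
In these constructions the velocity is prescribed from outside. It is natural to ask what a fluid can do when left to itself. We consider the Euler equation
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad \int_{\T^2}\omega\,dx=0,
\end{equation}
where $K=\nabla^\perp G$, $\Delta G=\delta_0-1$ and $x^\perp=(-x_2,x_1)$. The distribution function of $\omega$ is conserved, and
$\|Du\|_{h^1}\lesssim\|\omega\|_{h^1}\lesssim\|\omega\|_{L\log L}$. Thus by \cite{HSSS} a bound for the initial vorticity in $L\log L$ forces $T\gtrsim\log(1/\eps)$. The theory of Bouchut and Crippa \cite{BoCr}, \cite{BBC} extends to equi-integrable vorticities. It leaves open what happens under a bound on $\|\omega\|_{L^1}$ alone, which is the natural bound for point vortices and vortex sheets. Our main result shows that the mixing scale can then decay at an almost doubly exponential rate.

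\begin{theorem}\label{main}
There is a constant $C$ with the following property. For every $0<\eps<1/100$ there are a smooth solution of \eqref{euler} with $\|\omega\|_{L^1}\le1$ and a time
\[
T\le C\big(\log\log(1/\eps)\big)^2
\]
such that the flow of $u$ carries $\Omega_L$, at time $T$, to a set mixed at scale $\eps$.
\end{theorem}

In particular the Bianchini semi-norm used in \cite{HSSS}, which grows at most linearly in time for vorticity in $L\log L$, can be as large as $\exp(c\sqrt T)$ for Euler flows with $\|\omega\|_{L^1}\le 1$.

\subsection{\it An approach via point vortices}
The Euler equation enters through the next theorem, in which mixing plays no role. We write $W$ for the Wasserstein distance of order one on $\T^2$.

\begin{theorem}\label{univ}
Let $v$ be a smooth divergence free field on $\T^2\times[0,T]$ with mean zero and $|v|\le1$. Suppose that $\curl v=\nu_+-\nu_-$, where $\nu_\pm(t)$ are probability densities, bounded on $\T^2\times[0,T]$, with
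\[
W(\nu_\pm(t),\nu_\pm(s))\le|t-s|.
\]
Then for every $\delta>0$ there is a smooth solution of \eqref{euler} with $\|\omega\|_{L^1}\le200$ whose velocity $u$ and flow $\Phi^u$ satisfy
\[
\sup_{0\le t\le T}\Big(\|u(t)-v(t)\|_{L^1}+\int_{\T^2}|\Phi^u_t(x)-\Phi^v_t(x)|\,dx\Big)<\delta .
\]
\end{theorem}

\begin{corollary}\label{dense}
(i) Every smooth divergence free field of mean zero on $\T^2\times[0,T]$ is the limit in $L^\infty_tL^1_x$ of smooth solutions of \eqref{euler} whose vorticities are bounded in $L^1$.

(ii) Every measure preserving map of $\T^2$ is the limit in measure of time-one maps of smooth Euler flows.
\end{corollary}

To prove Theorem \ref{univ} we replace $\curl v$ by many weak point vortices and add a single small, fast dipole. Each time the dipole is scattered by a weak vortex it displaces that vortex slightly. The scattering angle depends so sensitively on the impact parameter that the whole sequence of encounters can be prescribed by the initial condition.

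Some related ideas should be credited. Stirring by point vortices goes back to Aref \cite{Ar2}, and the scattering of dipoles was studied in \cite{Ar1}, \cite{EA}. Glass and Horsin \cite{GH} obtained Lagrangian controllability by means of a boundary control; Dorsz and Glass later controlled point vortices by means of one externally driven vortex. Bru\`e, Colombo and Kumar \cite{BCK} used fast dipoles to cancel a Reynolds stress in a convex integration scheme, which produces weak solutions. The solutions here are smooth and there is no control. In our stirring scheme the motion at the finest scale pays for the motion at all coarser scales. This principle also underlies \cite{BC}, where it is applied to shifts.

\subsection*{\it This paper}
In \S\ref{reduction} we deduce the results above from two propositions. Proposition \ref{steer}, on steering point vortices, is proved in \S\ref{proofsteer}. Proposition \ref{stretch}, on stretching with bounded total vorticity, is proved in \S\ref{proofstretch}. In \S\ref{remarks} we comment on the limitations of the results.

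\section{The reduction to two propositions}\label{reduction}

\subsection{\it Steering point vortices}
Given circulations $\Gamma_i$ with sum zero and distinct points $z_i\in\T^2$, put
\[
u_i(z)=\sum_{k\ne i}\Gamma_kK(z_i-z_k).
\]
The point vortex system is $\dot z_i=u_i(z)$. Since $K$ is odd, $\sum_i\Gamma_iu_i=0$.

\begin{prop}\label{steer}
There is an absolute constant $g_0>0$ for which the following holds. Let $\gamma>0$, and let $\Gamma_0,\dots,\Gamma_n$ have sum zero, with $0<|\Gamma_i|\le g_0\gamma$. Let $z^*_0,\dots,z_n^*:[0,T]\to\T^2$ be Lipschitz paths, pairwise distinct at each time, such that almost everywhere
\begin{equation}\label{force}
\sum_i\Gamma_i\dot z_i^*=0,\qquad \sum_i|\Gamma_i|\,|\dot z^*_i-u_i(z^*)|\le\gamma^2/200 .
\end{equation}
Then for every $\delta>0$ the point vortex system with circulations $\Gamma_0,\dots,\Gamma_n,\gamma,-\gamma$ has a collision free solution $(z_0,\dots,z_n,z_+,z_-)$ on $[0,T]$ with $|z_i-z_i^*|<\delta$ and $|z_+-z_-|<\delta$.
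\end{prop}

\subsection{\it Proof of Theorem \ref{univ}}
Let $P\ge1$ be a bound for $\nu_\pm$. Take a small $\tau$ with $T/\tau\in\Z$, and then a much smaller $h$ with $1/h\in2\Z$. Let $M=\lfloor(10Ph^2)^{-1}\rfloor$.

For each sign and each time $k\tau$, choose $M$ points of the lattice $h\Z^2/\Z^2$ whose normalized counting measure tends weakly to $\nu_\pm(k\tau)$ as $h\to0$. We take them from one of the four cosets of $2h\Z^2$, according to the sign and the parity of $k$. This is possible since a coset has $h^{-2}/4$ points per unit area and at most $h^{-2}/10$ are needed. For small $h$ the points at time $k\tau$ can be matched to those of the same sign at time $(k+1)\tau$, with total length at most $2M\tau$ for each sign.

Place vortices of circulation $\pm1/M$ at the points chosen for time $0$. Add two auxiliary vortices, of circulation $1/M$ and $-1/M$, at $(h/3,h/3)$ and $(2h/3,2h/3)$. During $[k\tau,(k+1)\tau]$ move the vortices one at a time to their partners. Whenever a vortex moves, translate the auxiliary vortex of the opposite sign in the same way. Then $\sum\Gamma_i\dot z_i^*=0$.

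A displacement $a\in h\Z^2\setminus\{0\}$ is carried out along a polygonal path of length at most $3|a|$ which keeps distance $h/10$ from $\frac h3\Z^2\setminus\{0,a\}$; one follows the dual grid. All mutual distances then remain at least $h/10$. The moves can be completed at speed $12M$, so that $\sum|\Gamma_i||\dot z_i^*|\le24$.

At every time the empirical measures of the two signs differ from $\nu_\pm(t)$ by $O(\tau)$, when tested against functions of Lipschitz norm one. By the separation, the vortices within distance $s$ of $z_i^*$ contribute $O(Ps)$ to $u_i$. Cutting off $K$ at distance $s$ we get
\[
\max_i|u_i(z^*)-v(z_i^*)|+\Big\|\sum_i\Gamma_iK(\cdot-z_i^*)-v\Big\|_{L^1}\lesssim Ps+\tau s^{-2}.
\]
This is as small as we please. Hence the second sum in \eqref{force} is at most $30$, and Proposition \ref{steer} applies with $\gamma=80$. The field of the added dipole is small in $L^1$, because translation is continuous in $L^1$. We obtain a point vortex solution of total absolute circulation less than $200$ whose velocity field is close to $v$ in $L^\infty_tL^1_x$.

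Next we use the localization theorem of Marchioro and Pulvirenti \cite{MP} (see also \cite{BM}). It concerns a planar vortex blob of one sign and fixed circulation, initially supported in a disc of radius $\epsilon$ and bounded by $C\epsilon^{-2}$. The blob moves in its own field and in an external divergence free field whose Lipschitz norm is bounded independently of $\epsilon$. The conclusion is that on a bounded time interval its support stays within $o(1)$, as $\epsilon\to0$, of the trajectory of the external field issuing from the center of the disc.

Replace each of our vortices by a smooth blob of this kind. As long as the supports are separated, the theorem applies to each blob. The external field consists of the other blobs and of the smooth difference between $K$ and the planar kernel. By the usual continuity argument the supports follow the point vortices on $[0,T]$. This gives smooth solutions of \eqref{euler} with $u-v$ arbitrarily small in $L^\infty_tL^1_x$. Finally, since $\Phi^u_t$ preserves measure, Gronwall's inequality gives
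\[
\int|\Phi_t^u-\Phi_t^v|\,dx\le e^{T\|Dv\|_\infty}\int_0^T\|u-v\|_{L^1}\,dt .\qquad\qed
\]

\subsection{\it The cost of a rearrangement}
A {\it stage of cost at most $c$} is a field $v=\nabla^\perp\psi$ on $\T^2\times[0,1]$, of class $L^\infty_tBV_x$ and vanishing for $t$ near $0$ and $1$, with the following property. For some integer $m\ge1$ it is $1/m$-periodic in both variables and
\begin{equation}\label{stage}
|v|\le c,\quad\|\curl v(t)\|\le c,\quad \|\curl v(t)-\curl v(s)\|\le mc^2|t-s|.
\end{equation}
Here $\|\cdot\|$ is the total variation norm. A map {\it has cost at most $c$} if it is a composition of time-one maps of stages whose costs add up to at most $c$. Inversion and conjugation by translations preserve this property.

\begin{lemma}\label{realize}
A map of cost at most $c$ is a limit in measure of time-$T$ maps of smooth Euler flows with $\|\omega\|_{L^1}\le1$ and $T\le400c$.
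\end{lemma}

\begin{proof}
Mollifying a stage in space and time preserves \eqref{stage}, and the flows converge in measure by Ambrosio's stability theorem for divergence free $BV$ fields \cite{Am}. We may therefore assume that the stages are smooth. Run them in succession, slowing a stage of cost $c'$ so that it takes time $2c'$. If $\varpi$ is the resulting vorticity, with positive and negative parts $\varpi_\pm$, set
\[
\nu_\pm=\varpi_\pm+1-\tfrac12\|\varpi\|_{L^1}.
\]
Within a stage these are $1/m$-periodic probability densities. Transporting mass inside each period cell gives
\[
W(\nu_\pm(t),\nu_\pm(s))\le m^{-1}\|\nu_\pm(t)-\nu_\pm(s)\|_{L^1}\le|t-s|.
\]
Now apply Theorem \ref{univ} and slow the resulting solution by the factor $200$.
\end{proof}

\begin{lemma}\label{perm}
Consider disjoint dyadic squares of equal size and total area $\alpha$, each divided into $4^k$ congruent subsquares. Any permutations of the subsquares within each square are realized by a map of cost $O(16^k\sqrt\alpha)$, which moves each subsquare by a translation or a point reflection. Half turns of the squares themselves have cost $O(\sqrt\alpha)$.
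\end{lemma}

\begin{proof}
In time $2$ the square vortex with stream function $\min\{1,\max(x_1^2,x_2^2)\}$ gives $(-1,1)^2$ a half turn and fixes the exterior (cf.\ \cite[\S7]{HSSS}). After a linear change of variables we can turn a rectangle formed by two adjacent subsquares, which exchanges them. Doing this in all the squares at once, with a smooth time profile, is a stage of cost $O(\sqrt\alpha)$ with $m=1$. A permutation of the subsquares is a product of at most $16^k$ such exchanges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
For (i), the field $A^{-1}v(x,t/A)$ satisfies the hypotheses of Theorem \ref{univ} when $A$ is large, with $\nu_\pm$ defined as in Lemma \ref{realize}. The Euler equation is invariant under this scaling. For (ii), a measure preserving map is a limit in measure of permutations of small dyadic squares \cite{BG}. Apply Lemmas \ref{perm} and \ref{realize} and rescale time.
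\end{proof}

\subsection{\it Stretching at bounded cost}

\begin{prop}\label{stretch}
There are constants $0<c_1<1<C_1$ such that the following holds for all large integers $N$ and all integers $n$ with $C_1\log N\le n\le N$. There is a random map $\Psi$, every realization of which has cost at most $C_1$, such that for all $x,y\in\T^2$
\[
\mathbb P\Big(|\Psi(x)-\Psi(y)|\ge\min\{e^{c_1n}|x-y|,\,N^{-C_1n}\}\Big)\ge1-N^{-9}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N=\lceil\log_2(1/\eps)\rceil+10$. It suffices to find a map of cost $O(\log^2N)$ such that the image of $\Omega_L$ has density between $0.4$ and $0.6$ in every disc of radius $\eps$. Indeed Lemma \ref{realize} then reproduces this image up to a set of arbitrarily small measure.

\smallskip\noindent{\it Step 1: a random pattern.}
If a set occupies the left half of every dyadic square of one generation, a permutation of $16$ subsquares in each gives the same property for the next generation. By Lemma \ref{perm}, we can carry $\Omega_L$ at cost $O(k)$ to the set which occupies the left half of every dyadic square of side $2^{-k}$. This already settles the case of bounded $N$, so assume that $N$ is large.

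Put $D_*=4C_1^2\log^2N$ and choose $k=O(\log^2N)$ with $2^{1-k}<e^{-D_*}$. Give each square of side $2^{-k}$ a half turn, independently with probability $1/2$. Let $f_0$ be $1$ on the resulting set and $-1$ elsewhere. Then
\begin{equation}\label{decor}
\mathbb E\,f_0(x)f_0(y)=0\quad\text{if }|x-y|\ge e^{-D_*}.
\end{equation}

\smallskip\noindent{\it Step 2: stretching.}
Set $D_0=4N\log2$. As long as $D_i\ge D_*$, set
\[
n_i=\lfloor D_i/(2C_1\log N)\rfloor,\qquad D_{i+1}=D_i-c_1n_i .
\]
Then $C_1\log N\le n_i\le N$ and $D_{i+1}\le(1-c/\log N)D_i$. The recursion therefore stops after $J=O(\log^2N)$ steps.

Let $\Psi_i$ be independent maps given by Proposition \ref{stretch} with $n=n_i$, independent also of $f_0$. Since $N^{-C_1n_i}\ge e^{-D_i/2}\ge e^{-D_{i+1}}$, the map $\Psi_i$ takes two given points at distance at least $e^{-D_i}$ to distance at least $e^{-D_{i+1}}$, with probability at least $1-N^{-9}$. Let $f=f_0\circ\Psi_{J-1}\circ\dots\circ\Psi_0$. The set $\{f=1\}$ is the image of $\Omega_L$ under a map of cost $O(\log^2N)$. By \eqref{decor},
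\[
|\mathbb E f(x)f(y)|\le JN^{-9}\quad\text{if }|x-y|\ge2^{-4N}.
\]
So the mean of $f$ over a dyadic square of side $2^{-2N}$ has second moment at most $JN^{-9}+\pi2^{-4N}$. Let $\mathcal E$ be the union of those squares on which this mean exceeds $1/10$ in absolute value. By Chebyshev's inequality we can fix a realization with $|\mathcal E|\le N^{-8}$.

\smallskip\noindent{\it Step 3: dispersing the exceptional set.}
Let $\theta=1/(100N)$ and let $l$ be minimal with $4^{1-l}\le\theta$. For $j=0,\dots,N-1$ in turn, consider the dyadic squares of side $2^{-j}$ in which the current image of $\mathcal E$ has density greater than $\theta/4$. Their total area is at most $4|\mathcal E|/\theta$. In each of them, order the $4^l$ subsquares by density and deal them cyclically to the four children. The density in a child then exceeds that in its parent by at most $\theta$. In the remaining squares the children have density at most $\theta$ already. By Lemma \ref{perm} the total cost is
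\[
O\big(N\cdot N^2\cdot(N|\mathcal E|)^{1/2}\big)=O(1).
\]
These maps only permute the squares of side $2^{-2N}$. At the end the exceptional set has density at most $(N+1)\theta\le1/50$ in every dyadic square of side $2^{-N}$. Hence the rearranged $f$ has mean at most $0.12$ in absolute value on each such square. These squares fill all but one percent of any disc of radius $\eps$, and the proof is complete.
\end{proof}

\section{Proof of Proposition \ref{steer}}\label{proofsteer}

We write $p=z_+-z_-$ and $m=(z_++z_-)/2$. The unit vector $e=-p^\perp/|p|$ is the direction of flight of the dipole, and $p=|p|e^\perp$.

\subsection{\it Scattering by one vortex}
Consider three vortices $z_+,z_-,z$ in the plane, with circulations $1,-1,g$. Let $a=|z_--z|$, $b=|z_+-z|$, $c=|p|$, and let $A$ be the suitably signed area of the triangle. The equations of motion give
\begin{equation}\label{three}
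\frac{d}{dt}c^2=\frac{2gA}{\pi}\Big(\frac1{b^2}-\frac1{a^2}\Big),\qquad
\frac{d}{dt}a^2=\frac{2A}{\pi}\Big(\frac1{c^2}-\frac1{b^2}\Big).
\end{equation}
The Hamiltonian and the quantity $g(b^2-a^2)-c^2$ are conserved. Hence so are
\begin{equation}\label{inv}
D=c\,(a/b)^g,\qquad \beta=\frac{b^2-a^2}{D^2}+\frac{1-(b/a)^{2g}}{g}.
\end{equation}
Note that $b^2-a^2=2p\cdot(m-z)$. For a distant dipole, $D$ is approximately its size and $\beta D/2$ its impact parameter.

\begin{lemma}\label{scatter}
If $g\neq0$ is sufficiently small, there are $0<\beta_1<\beta_2$ with the following property. For $\beta\in[\beta_1,\beta_2]$, the orbit with $D=1$ on which the dipole arrives from infinity is collision free, and the dipole returns to infinity. The total angle $\Theta(\beta)$ through which $p$ turns is continuous in $\beta$, and $|\Theta(\beta_1)-\Theta(\beta_2)|>10\pi$.
\end{lemma}

\begin{proof}
With $s=b/a$ and $D=1$, the relations \eqref{inv} read
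\[
c=s^g,\qquad a^2=a_0(s)^2+\frac{\beta}{s^2-1},\qquad a_0(s)^2=\frac{s^{2g}-1}{g(s^2-1)} ,
\]
where $a_0(1)=1$. For $\beta>0$ a distant dipole corresponds to $s$ slightly larger than $1$. In particular the invariants and a large value of $a$ determine an approaching configuration up to a rigid motion.

Let $g$ and $\beta$ be small. On $1<s\le4$ we have $a+b>c$, since $a_0(s)(1+s)\ge2$ in the limit $g\to0$. Moreover
\[
\frac{(b-a)^2}{c^2}=s^{-2g}\Big((s-1)^2a_0(s)^2+\beta\,\frac{s-1}{s+1}\Big)
\]
is $C^1$-close on $[1,4]$ to $2(s-1)(s+1)^{-1}\log s$. It therefore crosses the value $1$ exactly once, and transversally, at a point $s_*\in(1,4)$.

For $1<s<s_*$ the triangle is nondegenerate, so $s$ is strictly monotone by \eqref{three}. By Heron's formula $A^2\approx s_*-s$ near $s_*$, so the orbit becomes collinear in finite time. A reflection combined with time reversal maps solutions to solutions. The orbit thus retraces its shapes and the dipole escapes.

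Where $a$ is large, $|\dot a|\gtrsim1$ and $p$ turns at the rate $O(a^{-2})$. Hence the part $a\ge\Lambda$ of the orbit contributes $O(1/\Lambda)$ to $\Theta$, and $\Theta$ is continuous.

Now let $\beta\to0$. The orbit passes arbitrarily close to the equilateral shape $a=b=c=1$, which is stationary. So the time spent in a fixed neighborhood of this shape tends to infinity. The time spent outside the neighborhood, with $a\le\Lambda$, stays bounded. Indeed, for $s$ near $1$ and $a$ away from $1$ the second equation in \eqref{three} bounds $|\dot a|$ below; for $s$ away from $1$ we use the first equation and the transversality at $s_*$. At the equilateral shape $\dot p=(g/2\pi)p^\perp$. Consequently $|\Theta(\beta)|\to\infty$, and the lemma follows.
\end{proof}

We let $g_0$ be the threshold in this lemma. After a change of the time unit the lemma applies to the circulations $\gamma,-\gamma,\Gamma_i$.

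\subsection{\it The itinerary}
The size of the dipole will be comparable to a small parameter $d$. In the rest of this section constants may depend on all the data of the proposition, but not on $d$, and $o(1)$ refers to $d\to0$. Continue $z^*$ slightly beyond time $T$ by the point vortex equations.

The dipole will make round trips from $z_0$ to the other vortices. For $j\geq1$, call a vector $\xi\in z_j-z_0+\Z^2$ {\it clear} if the planar segment from $z_0$ to $z_0+\xi$ contains no lift of a vortex except its two endpoints. If $\xi$ is not clear, then either a third vortex has a lift on its line, or $\xi$ is parallel to a lattice vector. Each alternative is one equation on the configuration.

For two nonparallel vectors $\xi,\xi'$ with the same $j$ these equations are independent. Either they can be solved for different vortices, or they confine one vortex to the intersection of two nonparallel lines. Thus the configurations for which neither vector is clear lie in countably many submanifolds of codimension two. After translating each path $z_i^*$ by a small generic vector, $z^*(t)$ never meets these submanifolds, and \eqref{force} holds with $150$ in place of $200$.

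Every sector of opening $\pi/2$ contains two nonparallel vectors of $z_j-z_0+\Z^2$ with length between $2$ and $9$. By compactness there is $0<r_0<1$ with the following property. For every $t$, every configuration $y$ sufficiently close to $z^*(t)$, every $j\ge1$ and every unit vector $\zeta$, there is $\xi\in y_j-y_0+\Z^2$ with
\begin{equation}\label{choice}
1\le|\xi|\le10,\qquad \xi^\perp\cdot\zeta\le-|\xi|/2,
\end{equation}
whose segment has distance at least $r_0$ from all other lifts of vortices.

Put
\[
\ell(y)=d\,\exp\Big(2\pi\gamma^{-2}\sum_{i<k}\Gamma_i\Gamma_kG(y_i-y_k)\Big).
\]
We define a model sequence of times $s_l$ and configurations $y^l$, starting with $s_0=0$ and $y^0=z^*(0)$. Given $(s,y)=(s_l,y^l)$, let $E_i=\Gamma_i(y_i-z_i^*(s))$. Choose $j\ge1$ with $|E_j|$ maximal, and choose $\xi$ as in \eqref{choice} with $\zeta$ the direction of $E_j$ (any direction if $E_j=0$). Set
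\begin{equation}\label{model}
\begin{aligned}
s_{l+1}&=s+\Delta,\qquad \Delta=4\pi\ell(y)|\xi|/\gamma,\\
y_i^{l+1}&=y_i+\Delta\,u_i(y)+(\delta_{ij}-\delta_{i0})\frac{2\gamma\ell(y)}{\Gamma_i}\,\frac{\xi^\perp}{|\xi|}.
\end{aligned}
\end{equation}
We always have $\sum_{i\ge0}E_i=0$. Let $E=\sum_{i\ge1}|E_i|$ and suppose that $E$ is small. By \eqref{force}, the term $\Delta u_i$ and the motion of $z^*$ together increase $E$ by at most $\gamma^2\Delta/140$. By \eqref{choice}, the last term in \eqref{model} decreases $|E_j|$ by at least
\[
\frac{\gamma^2\Delta}{40\pi}-O\big(d^2/|E_j|\big).
\]
Since $40\pi<140$, the quantity $E$ decreases whenever $E\ge Cd$. It changes by $O(d)$ in every step. Hence
\begin{equation}\label{track}
y^l=z^*(s_l)+O(d)
\end{equation}
for the $O(1/d)$ steps needed to pass beyond time $T$ by a fixed margin. This fixes the itinerary, that is, the sequence of indices $j$ and of lifts. Each round trip consists of two {\it legs}, along $\xi$ and back along $-\xi$.

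\subsection{\it Shooting}
Consider the family of solutions with initial data
\[
z_i=z_i^*(0),\quad m=z_0+\sqrt d\,(\cos\sigma,\sin\sigma),\quad p=\ell(z)(\cos\sigma,\sin\sigma)^\perp ,
\]
where $0\le\sigma\le6\pi$. Let $R=\min_i|m-z_i|$. While $z$ is near $z^*$ and $R$ is a large multiple of $|p|$, the equations of motion give
\begin{equation}\label{flight}
\dot m=\frac{\gamma e}{2\pi|p|}+O(R^{-1}),\quad \dot p=O\big(|p|R^{-2}\big),\quad \dot z_i=u_i(z)+O\big(|p|R^{-2}\big).
\end{equation}
Conservation of energy gives
\begin{equation}\label{energy}
|p|=\ell(z)\big(1+O(|p|/R)+O(\sqrt d)\big).
\end{equation}
Thus a leg takes time $O(d)$, during which the $z_i$ move by $O(d)$. Moreover, a flight which approaches or leaves a vortex, and stays at distance at least $R_0$ from all vortices, changes $e$ by $O(d/R_0)$.

Call a compact interval of parameters {\it prepared at $i$} if there is a continuous time $t(\sigma)$, up to which the solution exists, with these properties:
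\begin{itemize}
\item at time $t(\sigma)$ we have $|m-z_i|=\sqrt d$;
\item at that time the angle between $e$ and $m-z_i$ is at most $\pi/4$;
\item a continuous argument of $e(t(\sigma))$ varies by at least $6\pi$ over the interval.
\end{itemize}
The initial interval is prepared at $0$.

\begin{lemma}\label{shoot}
Let an interval be prepared at $i$, and let the next leg of the itinerary lead from $i$ to $k$. Suppose that on this interval $z(t(\sigma))$ is within $r_0/10^5$ of the model configuration. If $d$ is small, there is a subinterval prepared at $k$, on which the dipole flies along this leg and is then scattered by $z_k$. The scattering takes time $O(d^{3/2})$, and $|p|\approx d$ throughout.
\end{lemma}

\begin{proof}
Let $\zeta$ be the direction of the leg in the model. Pass to a subinterval on which $e(t(\sigma))$ sweeps from one end to the other of the arc of half-width $r_0/1000$ about $\zeta$, without leaving it. By \eqref{flight}, the dipole stays close to the segment and away from the other vortices.

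Fix a large constant $\Lambda$, and stop the dipole when $(m-z_k)\cdot\zeta=-\Lambda\ell(z)$, using the lift of $z_k$ at the end of the leg. Up to this time $R\gtrsim\Lambda d$, and $e$ has changed by $O(1/\Lambda)$. The crossing is transversal, so the state at this time is continuous in $\sigma$. Evaluate $D$ and $\beta$ in \eqref{inv} for the triple $z_+,z_-,z_k$, with $g=\Gamma_k/\gamma$.

At the two ends of the subinterval the dipole passes on opposite sides of $z_k$, at a distance bounded below independently of $d$. There $\beta$ has opposite signs and $|\beta|\gtrsim1/d$. We can therefore pass to a subinterval on which $\beta$ runs from one end to the other of the interval $[\beta_1,\beta_2]$ of Lemma \ref{scatter}, without leaving it.

On this subinterval $p\cdot(m-z_k)=O(d^2)$. So the dipole is approaching $z_k$ from a distance comparable to $\Lambda D$. Measure length in units of $D\approx d$ and time in units of $D^2/\gamma$. The triple then lies on the incoming part of an orbit of Lemma \ref{scatter}. The other vortices and the smooth part of $K$ perturb the rescaled equations by $O(d)$. By continuous dependence, uniformly on the compact range of $\beta$, the dipole is scattered and recedes to the distance $2\Lambda D$, with impact parameter $O(d)$.

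From there \eqref{flight} carries it almost radially to the distance $\sqrt d$, which it reaches transversally. From the stopping time to this time, $e$ turns through the angle $\Theta(\beta)+O(1/\Lambda)+o(1)$. Its direction at the stopping time lies in a small fixed arc. For large $\Lambda$ the final direction therefore varies by more than $6\pi$.
\end{proof}

\subsection{\it Conclusion}
Consider a solution which has followed the itinerary for some number of legs. Let $\xi$ be the vector of one of these legs, computed from the actual positions. Between the distances $\sqrt d$ from its two ends the flight is straight up to an angle $O(\sqrt d)$. By \eqref{flight} and \eqref{energy}, the leg takes time $2\pi\ell(z)|\xi|/\gamma+o(d)$, and at its midpoint
\[
p=\ell(z)\,\xi^\perp/|\xi|+o(d).
\]
Now consider the time between the midpoints of two successive legs, and let $i$ be the vortex visited in between. Since $K$ is odd, the mutual interactions of $z_i$, $z_+$ and $z_-$ cancel in $\Gamma_iz_i+\gamma p$. The dipole is far from the other vortices, and so
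\[
\frac d{dt}(\Gamma_iz_i+\gamma p)=\Gamma_iu_i(z)+O(d),\qquad \dot z_k=u_k(z)+O(d)\quad(k\ne i).
\]
Thus the visit adds $\gamma(p_{\rm in}-p_{\rm out})$ to $\Gamma_iz_i$, up to $o(d)$. A round trip along $\xi$ adds $2\gamma\ell\xi^\perp/|\xi|+o(d)$ at its far end. The visits to $z_0$ add up to minus the sum of these vectors, with an error $o(d)$ per trip and a boundary term $O(d)$.

The actual times and positions therefore satisfy the summed form of \eqref{model}, with total error $O(1/d)\cdot o(d)=o(1)$. For a fixed itinerary, the increments in \eqref{model} are Lipschitz in $y$ with constant $O(d)$. By the discrete Gronwall inequality, the actual times and positions differ from $(s_l,y^l)$ by $o(1)$. This is uniform in the solution and in the number of legs completed.

For small $d$ this verifies the hypothesis of Lemma \ref{shoot} at every leg, by induction. We obtain finitely many nested nonempty intervals. By \eqref{track}, any parameter in the last one gives the required solution. \qed

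\section{Proof of Proposition \ref{stretch}}\label{proofstretch}

We start from a uniform shear. Its vorticity is concentrated on thin layers, one after another. While it is active each layer is again a shear, and we repeat the construction inside it. The vorticity stays essentially nonnegative, so its mass does not grow. The waiting layers are strained by an irrotational flow, and this gives the stretching.

In this section all constants are absolute. Put
\[
q=2N^{10},\quad\eta=q^{-2},\quad r=q^{-5},\quad Q=[0,1]^2,
\]
\[
L(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad U(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]
The flow $L(t)$ has velocity $(0,x_1)$ and vorticity $1$. Suppose that $Z(t)$ is the flow of $\nabla^\perp H(t,a)$, with $H$ supported in $Q$. Then $L(t)Z(t)$ has stream function $x_1^2/2+\psi$, where $\psi(t,x)=H(t,L(t)^{-1}x)$.

\subsection{\it Layers}
Divide the plane into horizontal layers of thickness $\eta/q$, labelled periodically by $j=1,\dots,q$. Let $\sigma_j$ be Lipschitz functions on $[0,1]$ with
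\[
\sigma_j(0)=0,\qquad\sum_j\sigma_j=0,\qquad \sum_j|\sigma_j'|\le2q .
\]
Let $h(t,a_2)$ be the $\eta$-periodic $C^{1,1}$ function of mean zero with $\partial_2^2h=\sigma_j'(t)$ on the layers labelled $j$. Then $|\partial_2h|\le2\eta$ and $|h|\le2\eta^2$.

Let $\chi$ be a smooth cutoff supported in the interior of $Q$, equal to $1$ at distance at least $\eta$ from $\partial Q$, with $|\nabla^i\chi|\lesssim\eta^{-i}$. We call $H=\chi h$ the {\it layered Hamiltonian} of $(\sigma_j)$. It satisfies
\begin{equation}\label{layer}
|D^2H|\lesssim q,\qquad\int|D^2H|\,da\lesssim1 .
\end{equation}
Consider the part of a layer labelled $j$ that lies in $Q$, at distance at least $3\eta$ from $\partial Q$. It remains in the region $\chi=1$, and there the flow is affine with linear part $U(-\sigma_j(t))$.

We use two choices. Let $H_0$ be the layered Hamiltonian of $\sigma_j(t)=(-1)^j\tau t$, where $\tau$ is uniformly distributed in $[0,1]$. For the other choice, let $t_j=(j-1)/q$ and $I_j=[t_j,t_j+1/q)$. From now on $\sigma_j$ is defined by
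\[
\sigma_j'(t)=\frac{q\mathbf 1_{I_j}(t)-1}{1+t^2},
\]
and $H$ and $Y(t)$ denote the corresponding Hamiltonian and flow. Where $\chi=1$, the vorticity of $L(t)Y(t)$ on the layers labelled $j$ is
\begin{equation}\label{conc}
1+(1+t^2)\sigma_j'(t)=q\mathbf 1_{I_j}(t).
\end{equation}
The linear part of this flow is $F_j(t)=L(t)U(-\sigma_j(t))$, and $\sigma_j(t_j)=-\arctan t_j$.

Write $\langle\theta\rangle=(1+\theta^2)^{1/2}$. Let $R(\theta)$ be the rotation taking $(0,1)$ to $(1,\theta)/\langle\theta\rangle$, and set
\[
A(\theta)=R(\theta)^{-1}L(\theta)U(\arctan\theta)=\begin{pmatrix}0&-\langle\theta\rangle^{-1}\\ \langle\theta\rangle&\langle\theta\rangle\kappa(\theta)\end{pmatrix},
\]
where $\kappa(\theta)=\arctan\theta+\theta\langle\theta\rangle^{-2}$. Note that $\kappa'=2\langle\theta\rangle^{-4}\ge1/2$ on $[0,1]$. Put $A_j=A(t_j)$ and $R_j=R(t_j)$.

For $t\in I_j$ and $s=q(t-t_j)$ we have $\sigma_j(t)-\sigma_j(t_j)=s\langle t_j\rangle^{-2}+O(1/q)$. Direct multiplication gives $L(\theta)U(-s\langle\theta\rangle^{-2})L(\theta)^{-1}=R(\theta)L(s)R(\theta)^{-1}$. Therefore
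\begin{equation}\label{self}
F_j(t)A_j^{-1}=R_jL(s)+O(1/q).
\end{equation}
Up to a small error, an active layer undergoes a rotated copy of the original shear.

\subsection{\it The recursion}
For each $j$, tile the plane by translates of $rA_j^{-1}Q$. Keep the tiles which lie in $Q$, in a layer labelled $j$, at distance at least $3\eta$ from $\partial Q$. The tiles with a given label have total area at most $1/q$. All the tiles together cover $Q$ up to area $O(\eta)$. For a tile $P$ with label $j$, let $\pi_P:P\to Q$ be the affine bijection with linear part $r^{-1}A_j$.

Let $Z_0$ be the flow of $H_0$. Define $Z_k(t)=Y(t)$ outside the tiles, and
\[
Z_k(t)=Y(t)\circ\pi_P^{-1}\circ Z_{k-1}(s)\circ\pi_P\quad\text{on $P$}.
\]
Here $s=0$ before $I_j$, $s=q(t-t_j)$ on $I_j$, and $s=1$ afterwards.

Let $x_1^2/2+\psi_k$ be the stream function of $L(t)Z_k(t)$. For $t\in I_j$, the function $\psi_k$ is the sum of $H(t,L(t)^{-1}x)$ and one term
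\begin{equation}\label{child}
qr^2\,\psi_{k-1}\big(s,\;r^{-1}L(s)A_jF_j(t)^{-1}x+x_P(t)\big)
\end{equation}
for each tile labelled $j$. Here $x_P(t)$ is a translation vector, and the term is supported in the image of the tile. By \eqref{self}, the matrix $L(s)A_jF_j(t)^{-1}$ is within $O(1/q)$ of a rotation, and it has determinant one. So the Laplacian of \eqref{child} equals
$q\,\Delta\psi_{k-1}+O(|D^2\psi_{k-1}|)$, evaluated at the corresponding point.

Set
\[
B_k=\sup_t\int|D^2\psi_k|\,dx,\qquad V_k=\sup_t\int(1+\Delta\psi_k)_-\,dx .
\]
Both $B_0$ and $V_0$ are $O(1)$. At any time there are at most $1/(qr^2)$ terms \eqref{child}, so by \eqref{layer}
\[
B_k\le(1+C/q)B_{k-1}+C .
\]
By \eqref{conc}, the vorticity of $L(t)Y(t)$ equals $q$ on the supports of these terms. It is nonnegative except in the cutoff region, which has area $O(\eta)$. Hence
\[
V_k\le V_{k-1}+CB_{k-1}/q+Cq\eta .
\]
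For $n\le N$ it follows that $B_n\lesssim N$ and $V_n\lesssim1$. Since $\int\Delta\psi_n=0$, we conclude that
\begin{equation}\label{mass}
\int_{L(t)Q}|1+\Delta\psi_n|\,dx\le1+2V_n\lesssim1 .
\end{equation}

\subsection{\it The derivative}
Let $S=L(1)Z_n(1)$. Call $a\in Q$ {\it regular} if it lies in a nested chain of $n$ tiles, and its image under the corresponding maps $\pi_P$ has distance at least $4\eta$ from $\partial Q$ and at least $r$ from the boundaries of the layers. The other points have measure $O(n\eta)$.

If $a$ is regular, then $S$ is affine on the disc of radius $(r/C)^{n+1}$ about $a$. Let $j_n,\dots,j_1$ be the labels of the tiles, from the outermost to the innermost. The recursion gives
\[
DS(a)=\Pi\,U(\pm\tau)\,A_{j_1}\cdots A_{j_n},
\]
where $\Pi\in SL_2(\R)$ depends only on the labels and $\|\Pi\|\le C^{n+1}$. In particular the image of that disc contains a disc of radius $N^{-Cn}$ about $S(a)$. The set of points with a given sequence of labels has measure at most $q^{-n}$. In upper bounds for probabilities we may therefore treat the labels as independent and uniformly distributed.

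Fix a unit vector $\zeta$, and let $w=A_{j_1}\cdots A_{j_n}\zeta$. We need three estimates.

\smallskip
(a) {\it We have $|w|\ge e^{cn}$, except with probability $Ce^{-cn}$.}
The matrix $A(0)$ is a quarter turn and $A(1)$ is not orthogonal. Hence the $A(\theta)$, $0\le\theta\le1$, lie in no compact subgroup. They also preserve no finite union of lines. Indeed $A(\theta)$ maps the line through $(x,1)$ to the line through $(-\langle\theta\rangle^{-2}(x+\kappa(\theta))^{-1},1)$, which varies with $\theta$, and it maps the horizontal axis to the vertical one.

For independent, identically distributed, bounded matrices in $SL_2(\R)$ with these two properties, Furstenberg's theorem says that $k^{-1}\mathbb E\log|A(\theta_1)\cdots A(\theta_k)\zeta|$ tends to a positive limit, uniformly in the unit vector $\zeta$; see \cite[Part A, Chapters II and III]{BL}. Take the $\theta_i$ uniform in $[0,1]$, and fix $k$ for which the expectation is at least $2$ for all $\zeta$. By uniform continuity it is at least $1$ for the discrete distribution on the $t_j$, once $q$ is large. Azuma's inequality, applied to blocks of length $k$, proves (a).

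\smallskip
(b) {\it We have $|w_2|\gtrsim|w|/q$, except with probability $O(1/q)$.}
Write $w=A_{j_1}w'$, so that $|w_2|\ge|w_1'+\kappa(t_{j_1})w_2'|$. Since $\kappa'\ge1/2$ and $0\le\kappa<2$, this is less than $|w'|/q$ for only $O(1)$ values of $j_1$.

\smallskip
(c) {\it We have $|\Pi U(\pm\tau)w|\ge|w_2|/q$, except with probability $O(1/q)$ in $\tau$.}
This vector equals $X\pm\tau X'$, with $X=\Pi w$ and $X'=\Pi(w_2,0)$. Since $|\det(X,X')|=w_2^2$, one of $X,X'$ has length at least $|w_2|$. If $|X'|\ge|w_2|/2$, the exceptional $\tau$ have measure at most $4/q$. Otherwise there are none.

\smallskip
Suppose that $n\ge C_1\log N$ with $C_1$ large. Then, for $a$ uniformly distributed in $Q$, with probability at least $1-N^{-9}$,
\begin{equation}\label{gain}
a\text{ is regular and }\ |DS(a)\zeta|\ge e^{c_1n}.
\end{equation}

\subsection{\it Conclusion}
The set $L(t)Q$ is a fundamental domain for $\T^2$. Thus $L(t)Z_n(t)-(0,t/2)$ defines a flow on the torus. Its velocity has mean zero and is Lipschitz except for a jump of size one across $x_1=0$. By \eqref{mass}, its vorticity has total variation $O(1)$ at each time.

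The time dependence jumps only at multiples of $q^{-n}$. In between, $\psi_n$ is a sum of at most $N^{Cn}$ affine images of layered Hamiltonians. Their coefficients, and the time derivatives of these coefficients, are bounded by $N^{Cn}$. The Hessian of a layered Hamiltonian has $BV$ norm at most $N^C$. Reparametrize time, at speed at most $2$, so that the motion stops smoothly at each multiple of $q^{-n}$. The resulting field $v$ satisfies
\[
|v|\le N^{Cn},\quad\|\curl v(t)\|\lesssim1,\quad\|\curl v(t)-\curl v(s)\|\le N^{Cn}|t-s| .
\]
For an integer $m$ comparable to $N^{C'n}$, with $C'$ large, the field $m^{-1}v(mx,t)$ is therefore a stage of cost $O(1)$. Let $\Psi$ be its time-one map, conjugated by an independent uniformly distributed translation.

Fix $x\ne y$, and let $\zeta$ be the direction of a shortest lift of $y-x$. The position of $x$ in its period cell is uniformly distributed, so \eqref{gain} holds there with probability at least $1-N^{-9}$. If $y$ lies in the disc about $x$ on which $\Psi$ is affine, then $|\Psi(x)-\Psi(y)|\ge e^{c_1n}|x-y|$. If not, then by injectivity $\Psi(y)$ lies outside the image of that disc, and $|\Psi(x)-\Psi(y)|\ge m^{-1}N^{-Cn}$. Increasing $C_1$ if necessary, we obtain the proposition. \qed

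\section{Additional remarks}\label{remarks}

\subsection{\it On the hypotheses of Theorem \ref{univ}}
Some control of the time dependence of $v$ is necessary. The symmetrized weak formulation of \eqref{euler} (see \cite{De}, \cite{Sc}) shows that
\[
\Big|\frac d{dt}\int\varphi\,\omega\,dx\Big|\lesssim\|D^2\varphi\|_\infty\|\omega\|_{L^1}^2 .
\]
Vorticity of both signs is also necessary. If the vorticities were bounded below uniformly, the argument of those papers would force a smooth limit $v$ to solve the Euler equation itself.

\subsection{\it What is not proved}
The solution in Theorem \ref{main} depends on $\eps$. Its velocity is bounded in $L^p$ for every $p<2$, uniformly in $\eps$. Its energy and $\|Du\|_{L^1}$ are not controlled, because the vortex cores are taken very small. So Corollary \ref{dense} says nothing about sequences of bounded energy, and Theorem \ref{main} does not determine the optimal rate in \eqref{bressan} for $\mathcal Y=L^1$. We also do not claim that the time in Theorem \ref{main} is optimal. In particular, we do not know whether Euler flows with $\|\omega\|_{L^1}\le1$ can mix to every scale in bounded time.

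\begin{thebibliography}{99}

\bibitem{ACM} G. Alberti, G. Crippa, A. Mazzucato, {\it Exponential self-similar mixing by incompressible flows}, J. Amer. Math. Soc. 32 (2019), 445--490.

\bibitem{Am} L. Ambrosio, {\it Transport equation and Cauchy problem for BV vector fields}, Invent. Math. 158 (2004), 227--260.

\bibitem{Ar1} H. Aref, {\it Motion of three vortices}, Phys. Fluids 22 (1979), 393--400.

\bibitem{Ar2} H. Aref, {\it Stirring by chaotic advection}, J. Fluid Mech. 143 (1984), 1--21.

\bibitem{BBC} A. Bohun, F. Bouchut, G. Crippa, {\it Lagrangian solutions to the 2D Euler system with $L^1$ vorticity and infinite energy}, Nonlinear Anal. 132 (2016), 160--172.

\bibitem{BoCr} F. Bouchut, G. Crippa, {\it Lagrangian flows for vector fields with gradient given by a singular integral}, J. Hyperbolic Differ. Equ. 10 (2013), 235--282.

\bibitem{BL} P. Bougerol, J. Lacroix, {\it Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.

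\bibitem{BC} A. Bou-Rabee, W. Cooperman, {\it Superexponential mixing with shears and rotations}, arXiv:2612.03858.

\bibitem{BG} Y. Brenier, W. Gangbo, {\it $L^p$ approximation of maps by diffeomorphisms}, Calc. Var. Partial Differential Equations 16 (2003), 147--164.

\bibitem{Br} A. Bressan, {\it A lemma and a conjecture on the cost of rearrangements}, Rend. Sem. Mat. Univ. Padova 110 (2003), 97--102.

\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar, {\it Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.

\bibitem{BM} P. Butt\`a, C. Marchioro, {\it Long time evolution of concentrated Euler flows with planar symmetry}, SIAM J. Math. Anal. 50 (2018), 735--760.

\bibitem{CDL} G. Crippa, C. De Lellis, {\it Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008), 15--46.

\bibitem{De} J.-M. Delort, {\it Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991), 553--586.

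\bibitem{EA} B. Eckhardt, H. Aref, {\it Integrable and chaotic motions of four vortices II. Collision dynamics of vortex pairs}, Philos. Trans. Roy. Soc. London Ser. A 326 (1988), 655--696.

\bibitem{GH} O. Glass, T. Horsin, {\it Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches}, J. Math. Pures Appl. 93 (2010), 61--90.

\bibitem{HSSS} M. Had\v zi\'c, A. Seeger, C. K. Smart, B. Street, {\it Singular integrals and a problem on mixing flows}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 35 (2018), 921--943.

\bibitem{HS} L. Huysmans, A. R. Said, {\it Mixing estimates for passive scalar transport by BV vector fields}, arXiv:2504.03023.

\bibitem{MP} C. Marchioro, M. Pulvirenti, {\it Vortices and localization in Euler flows}, Comm. Math. Phys. 154 (1993), 49--61.

\bibitem{Sc} S. Schochet, {\it The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation}, Comm. Partial Differential Equations 20 (1995), 1077--1104.

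\bibitem{YZ} Y. Yao, A. Zlato\v s, {\it Mixing and un-mixing by incompressible flows}, J. Eur. Math. Soc. 19 (2017), 1911--1948.

\end{thebibliography}

\end{document}
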